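# GOODNESS-OF-FIT AND TWO-SAMPLE TESTS FOR MULTIVARIATE LOG-CONCAVE DENSITIES

Claude

*Autonomous unpublished manuscript*

Given $n$ observations from a log-concave density on $\mathbb R^d$, we test whether it equals a prescribed log-concave density, or the unknown log-concave density of a second sample. For every $d$, we determine both minimax $\mathbb L_1$ separation rates up to logarithmic factors. The goodness-of-fit rate is $n^{-4/(d+8)}$. The two-sample rate is the same for $d\le16$, but it is the slower rate $n^{-3/(d+2)}$ for $d\ge17$. Both are faster than the rate of estimation. The tests combine unbiased estimators of squared $\mathbb L_2$-norms by the method of Fromont and Laurent [*Ann. Statist.* **34** (2006) 680–720], over spaces built from the Macbeath regions of a convex body.

**1. Introduction.** Let $\mathcal F_d$ be the class of upper semicontinuous log-concave densities on $\mathbb R^d$, and let $Y_1,\dots,Y_n$ be an i.i.d. sample from an unknown $g\in\mathcal F_d$. We study two versions of the null hypothesis "$f=g$." In the goodness-of-fit problem, $f\in\mathcal F_d$ is given. In the two-sample problem, $f\in\mathcal F_d$ is known only through an independent sample $X_1,\dots,X_n$. Nothing else is assumed about location, scale, support or smoothness.

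Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. The uniform separation rate of a possibly randomized level $\alpha$ test is the infimum of the numbers $\rho$ such that its power is at least $1-\beta$ whenever $\|f-g\|_1\ge\rho$. Minimizing over tests defines $\rho_n^{\rm gof}(f)$ in the first problem and $\rho_n^{\rm two}$ in the second. We put $\rho_n^{\rm gof}=\sup_{f\in\mathcal F_d}\rho_n^{\rm gof}(f)$.

Log-concavity is a central model of shape-constrained inference [19], and its estimation theory is well developed. Following Kim and Samworth [15] and Diakonikolas, Kane and Stewart [10], Kur, Dagan and Rakhlin [16] showed that the minimax rate of estimation in $\mathbb L_1$ is $n^{-2/(d+4)}$, up to logarithmic factors.

Less is known about testing. For $d=1$, Diakonikolas, Kane and Nikishkin [7, 8] obtained the exponent $4/9$ in both problems. The multivariate extensions of their method [6, 9] concern histograms and unions of axis-parallel rectangles. For $d\ge2$, the best bound for $\mathcal F_d$ that we know of is the rate $n^{-2/(d+4)}$ obtained by estimating the densities.

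Concavity is often compared with two derivatives, for which Ingster's theory [14] suggests the rate $n^{-4/(d+8)}$. For Hölder classes, moreover, the one-sample and two-sample rates agree [2]. But a log-concave density can fall abruptly along an unknown convex surface, so these results do not apply. We prove that, up to powers of $\log n$,

$$
\rho_n^{\rm gof}\approx n^{-4/(d+8)},\qquad
\rho_n^{\rm two}\approx\begin{cases}n^{-4/(d+8)},&d\le16,\\ n^{-3/(d+2)},&d\ge17.\end{cases}\tag{1.1}
$$

Equivalently, detecting a distance $\varepsilon$ takes about $\varepsilon^{-(d+8)/4}$ observations in the first problem, and $\varepsilon^{-(d+8)/4}+\varepsilon^{-(d+2)/3}$ in the second.

Our method comes from Fromont and Laurent [11]. They estimate squared $\mathbb L_2$-norms of projections by $U$-statistics over a collection of spaces, and compare each statistic with its own null quantile at a jointly calibrated level. We use the version with random signs due to Fromont, Laurent and Reynaud-Bouret [12]. What is new in the tests is the collection of spaces. It consists of piecewise affine functions on anisotropic boxes that follow the boundary of a convex body. The discrepancy may lie at any depth in this body and at any resolution, and multiple testing lets us examine all of these together.

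The geometric tools go back to Macbeath [18] and Bárány and Larman [4]. Nets like ours are used for polytope approximation in [1]. Multilevel tests for spatially inhomogeneous alternatives were studied by Lepski and Spokoiny [17].

Section 2 treats goodness of fit and Section 3 the two-sample problem. The lower bounds are stated in Section 4, and Section 5 contains the proofs.

We write $|E|$ for volume, $\#I$ for cardinality, $f(E)=\int_Ef$ and $L=\log n$. All log-concave functions are taken upper semicontinuous. Positive constants $c,C$ depend only on $d,\alpha,\beta$, and $n$ is assumed larger than such a constant. The notation $a\lesssim b$ means $a\le CL^Cb$.

**2. A goodness-of-fit test.** When $f$ is known, we simulate $X_1,\dots,X_n$ from it. One procedure then serves for both problems.

2.1. *Description of the test.* Draw independent uniform signs $\sigma_1,\dots,\sigma_n$. Set $Z_i=X_i$ if $\sigma_i=1$ and $Z_i=Y_i$ otherwise. When $f=g$, the signs are independent of the $Z_i$'s.

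Let $\{S_m,\ m\in\mathcal M\}$ be a collection of at most $n$ finite-dimensional subspaces of $\mathbb L_2(\mathbb R^d)$. The functions of $S_m$ vanish outside a set $\Omega_m$. Let $\Pi_m$ be the orthogonal projection onto $S_m$, and let $K_m(x,y)=\sum_lp_l(x)p_l(y)$ for an orthonormal basis $(p_l)$ of $S_m$. Then

$$
T_m=\frac1{n(n-1)}\sum_{i\ne j}\sigma_i\sigma_jK_m(Z_i,Z_j)
$$

has mean $\|\Pi_m(f-g)\|_2^2/4$. We add a scan over halfspaces $H$,

$$
T_0=\sup_H\frac{|\sum_i\sigma_i\mathbb I_H(Z_i)|}{(1+\sum_i\mathbb I_H(Z_i))^{1/2}},
$$

and put $\mathcal M_0=\mathcal M\cup\{0\}$.

Keep the $Z_i$'s fixed and redraw the signs. Under this conditional law, let $t_m(u)$ be the $(1-u)$ quantile of $T_m$. Let $u_\alpha$ be the largest multiple of $\alpha/\#\mathcal M_0$ in $]0,\alpha]$ for which the event $\{\max_m(T_m-t_m(u))>0\}$ has conditional probability at most $\alpha$. The first multiple qualifies by the union bound.

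We reject when $T_m>t_m(u_\alpha)$ for some $m\in\mathcal M_0$. The level is at most $\alpha$ for every common distribution of the two samples.

2.2. *The power of the test.* We attach a collection of spaces to each convex body $A$. For $y\in A$, let

$$
D(y)=(A-y)\cap(y-A).
$$

The set $y+D(y)$ is the Macbeath region of $y$. Put $\lambda=1/(18d)$ and

$$
A_*=\{y\in A:\ |D(y)|\ge n^{-(d+1)}|A|\}.
$$

Choose a maximal family $(y_i)$ in $A_*$ such that the sets $y_i+\lambda D_i$ are pairwise disjoint, where $D_i=D(y_i)$. Auerbach's lemma provides centered parallelepipeds $E_i$ with $E_i\subset D_i\subset dE_i$. We call $B_i=y_i+E_i/3$ an *inner box*, and group the indices into layers

$$
I_k=\{i:\ 2^{-k-1}<|D_i|/|A|\le2^{-k}\},\qquad k\ge0.
$$

By Lemma 1 below and greedy coloring, each layer splits into at most $(72d)^d$ classes, each consisting of pairwise disjoint inner boxes.

Let $\mathcal C_j$ be the partition of $Q=[-1,1]^d$ into cubes of side $2^{-j}$. The *cells of level* $j$ of a parallelepiped are the images of these cubes under an affine map from $Q$ onto it. For each class and each $0\le j\le\log_2n$, we take the space of functions that vanish outside the boxes of the class and are affine on each of their cells of level $j$. These are the *inner models* of $A$. There are at most $CL^2$ of them.

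The first theorem holds for any fixed collection.

THEOREM 1. *Let $f,g$ be bounded densities, and put $b_m=\sup_{\Omega_m}\max(f,g)$. There is a constant $C_0$ such that the test rejects with probability at least $1-\beta$, unless both of the following conditions hold.*

(a) *For every halfspace $H$,*
$$
f(H)\le3g(H)+C_0L/n\quad\text{and}\quad g(H)\le3f(H)+C_0L/n.
$$

(b) *For every $m\in\mathcal M$,*
$$
\|\Pi_m(f-g)\|_2^2\le C_0\,b_m\sqrt{\#\mathcal M_0\,\dim S_m}\,/\,n.
$$

2.3. *Uniform separation rates.* A known density supplies its own convex body.

THEOREM 2. *Let $f\in\mathcal F_d$, and use the inner models of $A=\{f\ge n^{-4}\|f\|_\infty\}$. The test has level $\alpha$. Its power is at least $1-\beta$ against every $g\in\mathcal F_d$ such that*
$$
\|f-g\|_1\ge C(\log n)^Cn^{-4/(d+8)}.
$$

COMMENTS. (i) The constants do not depend on $f$.

(ii) The models need not approximate $g$ well, since $g$ may drop to zero inside a box. We show that such a drop is already visible at a coarse resolution. This step plays the part of the inequality of Ingster used in Corollary 2 of [11].

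**3. A two-sample test.** Now the convex body must come from the data. The mass left outside it can be much larger than the distance to be detected, so further models are needed.

3.1. *Description of the test.* For convenience, let each sample have size $2n$. Let $A_f$ and $A_g$ be the convex hulls of the first halves, and set $A=A_f\cap A_g$. We apply Section 2.1 to the second halves. If $A$ has empty interior, take $\mathcal M=\varnothing$. Otherwise take the inner models of $A$ together with the following ones.

For $i\in I_k$ and $k\le\log_2n$, define the *outer box* $O_i=y_i+5dE_i$. List these boxes by increasing volume. Let $P_i$ be what remains of $O_i$ after removing $A$ and all earlier outer boxes. For $0\le j,k\le\log_2n$, the *outer model* $(k,j)$ consists of the functions that vanish outside

$$
U_k=\bigcup_{i\in I_k}P_i
$$

and that, for each $i\in I_k$, are affine on the intersection of $P_i$ with each cell of level $j$ of $O_i$. The whole collection still has at most $CL^2$ elements.

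3.2. *Uniform separation rates.*

THEOREM 3. *This test has level $\alpha$. Its power is at least $1-\beta$ for all $f,g\in\mathcal F_d$ such that*
$$
\|f-g\|_1\ge C(\log n)^C\big(n^{-4/(d+8)}+n^{-3/(d+2)}\big).
$$

COMMENT. The first term comes from $A$ and the second from its complement. The second is of larger order exactly when $d>16$.

**4. Lower bounds.** Neither exponent can be improved.

THEOREM 4. (i) *If $f$ is the standard Gaussian density, then $\rho_n^{\rm two}\ge\rho_n^{\rm gof}(f)\ge cn^{-4/(d+8)}$.*

(ii) *If $d\ge2$, then $\rho_n^{\rm two}\ge cn^{-3/(d+2)}$.*

COMMENTS. (i) Theorems 2–4 prove (1.1). We have not optimized the logarithmic factors, and we do not determine whether any is necessary. The dependence of the constants on $d$ is not studied.

(ii) After an affine change of variables, the densities used for part (ii) are bounded by a constant and supported in a fixed compact set. So two-sample testing can be polynomially harder than goodness of fit even for uniformly bounded densities. The known gap for discrete distributions [5] relies on heavy atoms.

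(iii) Part (i) is Ingster's argument [14]. Removing independent caps from a convex body is a familiar device in estimation; see [15]. In part (ii), the two densities share the same caps and differ only in how they decrease across each cut. The unknown height and slope of the cuts hide this difference.

**5. Proofs.**

5.1. *Proof of Theorem* 1. Suppose that (b) fails for some $m$. Put $\theta=\mathbb ET_m$ and $\tau=b_m\sqrt{\dim S_m}/n$. The density of $Z_1$ is at most $b_m$ on $\Omega_m$, so

$$
\mathbb EK_m(Z_1,Z_2)^2\le b_m^2\dim S_m,\qquad
\mathbb E\big[\tfrac12\Pi_m(f-g)(Z_1)\big]^2\le b_m\theta.
$$

The variance formula for $U$-statistics gives $\operatorname{Var}T_m\le4\theta\tau+4\tau^2$.

With redrawn signs, $T_m$ is conditionally centered, and its conditional variance $s^2$ satisfies $\mathbb Es^2\le4\tau^2$. Chebyshev's inequality gives $t_m(u_\alpha)\le s\sqrt{\#\mathcal M_0/\alpha}$. This is at most $C\tau\sqrt{\#\mathcal M_0}$ with probability $1-\beta/2$. If $C_0$ is large, this bound is less than $\theta/2$, while $T_m\ge\theta/2$ with probability $1-\beta/2$.

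Suppose next that (a) fails for some $H$, and put $q=(f(H)+g(H))/2$. Then $nq\ge C_0L/2$. The sum $\sum_i\sigma_i\mathbb I_H(Z_i)$ has mean at least $nq/2$ in absolute value, and $\sum_i\mathbb I_H(Z_i)$ has mean $nq$. Both have variance at most $nq$. Hence $T_0\ge c\sqrt{C_0L}$ with probability $1-\beta$.

Halfspaces cut out at most $(n+1)^{d+1}$ subsets of the $Z_i$'s. Hoeffding's inequality therefore gives $t_0(u_\alpha)\le C\sqrt L$, and a large $C_0$ forces rejection. $\square$

5.2. *Geometric lemmas.* Here $|A|=1$. We use the following result of Bárány and Larman [4], also presented in [3]: for all $\mu>0$,

$$
|\{y\in A:\ |D(y)|\le\mu\}|\le C\mu^{2/(d+1)}.\tag{5.1}
$$

It combines their bound on the volume of the wet part with the comparison between Macbeath regions and minimal caps. For $d=1$ it is immediate.

LEMMA 1. (i) *For each $y\in A_*$ there is an $i$ with $y\in y_i+3\lambda D_i\subset y_i+E_i/6$ and $D_i/2\subset D(y)\subset2D_i$.*

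(ii) *One has $|A\setminus A_*|\le Cn^{-2}$ and $\#I_k\le C2^{k(d-1)/(d+1)}$.*

(iii) *An inner box meets at most $(72d)^d$ inner boxes, itself included.*

PROOF. Let $z=y+sw$, with $w\in D(y)$ and $0\le s<1$. Then

$$
(1-s)D(y)\subset D(z)\subset(1+s)D(y).\tag{5.2}
$$

The first inclusion follows from convexity. For the second, if $e\in D(z)$, then $y\pm e/(1+s)=[(z\pm e)+s(y-w)]/(1+s)$ belongs to $A$.

Consequently, if $s\le1/3$ and $y+sD(y)$ meets $y'+sD(y')$, then

$$
D(y')/2\subset D(y)\subset2D(y'),\qquad y\in y'+3sD(y').\tag{5.3}
$$

Maximality of the family and (5.3) with $s=\lambda$ prove (i).

For $i\in I_k$, the disjoint sets $y_i+\lambda D_i$ have volume at least $c2^{-k}$. By (5.2), they lie in $\{y:|D(y)|\le2^{d-k}\}$. Both parts of (ii) now follow from (5.1).

If $B_l$ meets $B_i$, apply (5.3) with $s=1/3$. The set $y_l+\lambda D_l$ lies in $y_i+2D_i$ and has volume at least $(\lambda/2)^d|D_i|$. There are at most $(4/\lambda)^d$ such disjoint sets. $\square$

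The next lemma locates points outside $A$ by means of regions inside it.

LEMMA 2. *Let $x\notin A$, $K=\operatorname{conv}(A\cup\{x\})$ and $0<v\le2^{-3d-2}$. Suppose that $|K\cap H|\le v$ for every halfspace $H$ disjoint from $A$. Then there is a $y\in A$ with*
$$
x\in y+2D(y),\qquad 4v\le|D(y)|\le2^{d+2}v.
$$

PROOF. Since $\int_A|D(y)|\,dy=2^{-d}$, some $o\in A$ has $|D(o)|\ge2^{-d}$. Write $D_K(y)=(K-y)\cap(y-K)$. Its volume is continuous in $y$. It vanishes at the extreme point $x$, and it is at least $|D(o)/2|\ge4^{-d}$ at $(x+o)/2$. Choose $y$ between these two points with $|D_K(y)|=2^{d+2}v$. Since $2y-x\in[x,o]$, we have $x\in y+D_K(y)$.

Suppose that some $z\in y+D_K(y)/2$ lies outside $A$. Take a halfspace $H$ disjoint from $A$ with $z$ on its boundary. It contains half the volume of $z+D_K(y)/2\subset K$. This gives $|K\cap H|\ge2v$, a contradiction. Hence $D_K(y)/2\subset D(y)\subset D_K(y)$, which proves the lemma. $\square$

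We also need three elementary facts. For $p\in\mathcal F_d$ with $M=\|p\|_\infty$,

$$
p(\{p\le rM\})\le2^d\sqrt r\quad(r>0),\qquad
|\{p\ge e^{-s}M\}|\le es^d/M\quad(s\ge1).\tag{5.4}
$$

Indeed, let $x_0$ be a mode. Integrating $\sqrt{Mp(x)}\le p((x+x_0)/2)$ gives $\int\sqrt p\le2^d/\sqrt M$, and the first bound follows. For the second, the homothety of center $x_0$ and ratio $1/s$ maps the level set into $\{p\ge M/e\}$, whose volume is at most $e/M$.

Finally, for a convex body $K$,

$$
p(H)\le\frac1{4d}\ \text{ for all halfspaces $H$ disjoint from $K$}\quad\Longrightarrow\quad M|K|\ge c.\tag{5.5}
$$

By John's theorem, $K$ lies in a parallelepiped of volume at most $C|K|$. Its complement is a union of $2d$ halfspaces, so the parallelepiped has mass at least $1/2$.

5.3. *Approximation lemmas.* For a cube $\Gamma$, put $e_F(\Gamma)=\inf_\ell\sup_\Gamma|F-\ell|$, where $\ell$ ranges over affine functions.

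LEMMA 3. *Let $F:\mathbb R^d\to[0,1]$ be log-concave, and let $u=2^{-j}$.*

(i) *For $\Lambda,r>0$, the cubes $\Gamma\in\mathcal C_j$ whose $r$-neighborhood lies in $K=\{F\ge e^{-\Lambda}\}$ satisfy $\sum|\Gamma|e_F(\Gamma)\le C\Lambda u^2/r$.*

(ii) *For every $r\ge u$, one can remove from $\mathcal C_j$ cubes of total volume at most $Cr$ so that the others satisfy $\sum|\Gamma|e_F(\Gamma)\le C(j+1)u^2/r$.*

PROOF. First let $\varphi$ be convex and $\kappa$-Lipschitz on $\mathbb R^d$. Fix $x\in\Gamma$ and subtract a supporting affine function at $x$. The result is convex and nonnegative. Its value at $y\in\Gamma$ is at most its average over $y+uQ$, hence at most $2^d$ times its average over $x+2uQ$. Thus, with $S$ uniform on $2uQ$,

$$
e_\varphi(\Gamma)\le2^d\,\mathbb E[\varphi(x+S)+\varphi(x-S)-2\varphi(x)].
$$

Along any line parallel to $S$, the second difference has integral at most $2\kappa|S|^2$. Integrating over $x\in Q$ gives

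$$
\sum_{\Gamma\in\mathcal C_j}|\Gamma|e_\varphi(\Gamma)\le C\kappa u^2.\tag{5.6}
$$

The points whose $r$-neighborhood lies in $K$ form a convex set, on which $-\log F$ is $(\Lambda/r)$-Lipschitz. By infimal convolution, extend it to a nonnegative convex function $\varphi$ on $\mathbb R^d$ with the same Lipschitz constant. On that set, $F=(\varphi+e^{-\varphi})-\varphi$. Both terms are convex and $(\Lambda/r)$-Lipschitz, so (5.6) proves (i).

For (ii), remove every cube if $r\ge1$. Otherwise take $\Lambda=2(j+1)$ and remove the cubes within distance $r$ of $\partial K$. Their volume is at most $Cr$ because $K$ is convex. Each remaining cube either is covered by (i) or lies outside $K$, where $F\le e^{-\Lambda}\le u^2/r$. $\square$

In the next two lemmas, $F_1,F_2:\mathbb R^d\to[0,1]$ are log-concave and $F=F_1-F_2$. Given a measurable $P\subset Q$, let $\pi_j$ be the orthogonal projection in $\mathbb L_2(P)$ onto the functions that are affine on each $\Gamma\cap P$, $\Gamma\in\mathcal C_j$. These spaces are nested. The Cauchy–Schwarz inequality gives, for $\Gamma\in\mathcal C_j$,

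$$
\int_{\Gamma\cap P}|F-\pi_jF|\le|\Gamma|e_F(\Gamma),\qquad
\int_{\Gamma\cap P}|\pi_{j+1}F-\pi_jF|\le|\Gamma|e_F(\Gamma).\tag{5.7}
$$

LEMMA 4. *Let $P=Q$ and $\Lambda\ge1$. If $F_1\ge e^{-\Lambda}$ on $3Q$, then for all $j\ge0$,*
$$
\int_{Q/2}|F|\le C\|\pi_jF\|_2+C\Lambda^24^{-j}.
$$

PROOF. Let $w=2^{-j_0}$ be the largest power of $2$ not exceeding $1/(8\sqrt d\Lambda)$. For $j<j_0$, the claim follows from $|F|\le1$. Assume $j\ge j_0$. Call a cube $\Gamma\in\mathcal C_{j_0}$ contained in $Q/2$ *bad* if its $w$-neighborhood is not contained in $K=\{F_2\ge e^{-\Lambda-1}\}$.

By Lemma 3(i) with $r=w$ and by (5.7), the cubes that are not bad contribute at most $\|\pi_jF\|_1+C\Lambda^24^{-j}$.

A bad cube $\Gamma$ is within distance $w$ of a halfspace disjoint from $K$. This halfspace contains a grid cube $\Gamma'$ whose points are all within $4\sqrt dw\le1/(2\Lambda)$ of every point of $\Gamma$. In particular, $\Gamma'\subset Q$. The function $\log F_1$ is $\Lambda$-Lipschitz on $Q$, and $F_2\le F_1/2$ on $\Gamma'$. Hence $F_1(\Gamma)\le2F_1(\Gamma')\le4F(\Gamma')$, and

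$$
\int_\Gamma|F|\le2F_1(\Gamma)+|F(\Gamma)|\le8|F(\Gamma')|+|F(\Gamma)|.
$$

Each $\Gamma'$ is used at most $C$ times. Also, $F$ and $\pi_jF$ have the same integral on every cube of $\mathcal C_{j_0}$. So the bad cubes contribute at most $C\|\pi_jF\|_1\le C\|\pi_jF\|_2$. $\square$

LEMMA 5. *For every measurable $P\subset Q$ and every $J\ge0$,*
$$
\int_P|F|\le C(J+1)^22^{-J}+C\sum_{j=0}^J2^{J/2-j}\|\pi_jF\|_2.
$$

PROOF. Write

$$
F=\pi_0F+\sum_{j<J}(\pi_{j+1}F-\pi_jF)+(F-\pi_JF).
$$

The first term has $\mathbb L_1$-norm at most $C\|\pi_0F\|_2$. For $j\le J$, apply Lemma 3(ii) to $F_1$ and $F_2$ with $r=2^{J-2j}\ge2^{-j}$. By (5.7), the retained cubes contribute at most $C(j+1)2^{-J}$ to the term of level $j$.

For $j<J$, the removed cubes contribute at most $C\sqrt r\,\|\pi_{j+1}F\|_2$, by the Cauchy–Schwarz inequality. For $j=J$, they contribute at most $C2^{-J}$, by (5.7) and $e_F\le1$. $\square$

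5.4. *Proof of Theorem* 2. Put $h=f-g$ and $\varepsilon=n^{-4/(d+8)}$. Conditions (a) and (b) and the $\mathbb L_1$-distance are unchanged when the densities and the models are dilated together. We may thus assume $|A|=1$.

PROPOSITION 1. *Let $f,g\in\mathcal F_d$ satisfy* (a), *and satisfy* (b) *for the inner models of $A$, with $\#\mathcal M\le CL^2$. Assume that*
$$
f\ge n^{-4}\|f\|_\infty\ \text{on }A,\qquad
f(H)\le CL/n\ \text{ for all halfspaces $H$ disjoint from }A.\tag{5.8}
$$
*Then $\|f\|_\infty\ge c$, $\ \max(\|f\|_\infty,\|g\|_\infty)\lesssim1$ and $\int_A|h|\lesssim\varepsilon$.*

PROOF. By (5.4), (5.5) and (5.8), $c\le\|f\|_\infty\le CL^d$. Let $K=\{g\ge n^{-4}\|g\|_\infty\}$. By (5.4) and (a), halfspaces disjoint from $K$ have $f$-mass at most $CL/n$. Thus (5.5) gives $\|f\|_\infty|K|\ge c$, and (5.4) then gives $\|g\|_\infty\le CL^d\|f\|_\infty$.

By Lemma 1, the sets $y_i+E_i/6$ cover $A$ except for a volume $Cn^{-2}$. There are at most $CL$ classes, so it suffices to treat one class $I\subset I_k$. Put $\delta=2^{-2k/(d+1)}$. Then

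$$
\#I\le C\delta^{-(d-1)/2},\qquad\sum_{i\in I}|B_i|\le C\delta.
$$

If $\delta\le\varepsilon$, the bound on the densities is enough.

Otherwise, divide both densities by the larger of their maxima and map $B_i$ onto $Q$. The set $y_i+E_i\subset A$ is mapped onto $3Q$, so Lemma 4 applies with $\Lambda=5L$. Let $m$ be the model of class $I$ and level $j$. Summing over $I$, and using the Cauchy–Schwarz inequality and (b), we get

$$
\begin{aligned}
\sum_{i\in I}\int_{y_i+E_i/6}|h|
&\lesssim\sqrt\delta\,\|\Pi_mh\|_2+\delta4^{-j}\\
&\lesssim\delta^{1/2-(d-1)/8}2^{jd/4}n^{-1/2}+\delta4^{-j}.
\end{aligned}
$$

Choose $j$ with $4^j\le\delta/\varepsilon<4^{j+1}$. The last line is at most $C(\delta^{5/8}\varepsilon^{-d/8}n^{-1/2}+\varepsilon)\le C\varepsilon$. $\square$

For the body of Theorem 2, (5.4) gives $f(A^c)\le2^dn^{-2}$, so (5.8) holds. Under (a) and (b),

$$
\|h\|_1=2\int h_+\le2\int_A|h|+2f(A^c)\lesssim\varepsilon.
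$$

A larger distance therefore makes (a) or (b) fail, and Theorem 1 applies. $\square$

5.5. *Proof of Theorem* 3. Condition on the first halves of the samples. The collection is then fixed, which gives the level.

By (5.4) and convexity of level sets, $f\ge n^{-4}\|f\|_\infty$ on $A_f$ with probability at least $1-2^d/n$. By the $\varepsilon$-net theorem [13], with probability at least $1-1/n$, every halfspace of $f$-mass greater than $CL/n$ contains one of the $n$ points. The same statements hold for $g$.

We work on the intersection of these four events, which has probability at least $1-\beta/2$. By Theorem 1 with $\beta/2$ in place of $\beta$, it remains to bound $\|h\|_1$ under (a) and (b).

5.5.1. *The contribution of $A$.* By (a), a halfspace that misses $A_f$ or $A_g$ has mass at most $CL/n$ under both densities. The two hulls therefore cannot be separated, and $A\ne\varnothing$.

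Denote support functions by $s$. Linear programming duality gives

$$
s_A(e)=\min_{e_1+e_2=e}\{s_{A_f}(e_1)+s_{A_g}(e_2)\}.
$$

So a halfspace disjoint from $A$ is covered by at most two halfspaces, each missing one of the hulls. It follows that both $f$ and $g$ satisfy (5.8). In particular, $A$ is not contained in a hyperplane, and we normalize $|A|=1$. Proposition 1 now applies.

5.5.2. *An upper bound for the densities outside $A$.* We show that

$$
\max(f,g)\lesssim2^k/n\ \text{ on }U_k,\qquad
f\lesssim1/n\ \text{ outside }A\cup\bigcup_kU_k.\tag{5.9}
$$

Let $p\in\{f,g\}$, $x\notin A$ and $a=p(x)>0$. Put $K=\operatorname{conv}(A\cup\{x\})$. A halfspace $H$ that misses $A$ and meets $K$ contains $x$. Shrink $K\cap H$ toward $x$ by the factor $1/L$. The image lies in $H$, and its points have the form $(1-s)x+sw$ with $w\in A$ and $s\le1/L$. At these points,

$$
p\ge a^{1-s}(n^{-4}\|p\|_\infty)^s\ge e^{-4}a.
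$$

Thus $e^{-4}aL^{-d}|K\cap H|\le p(H)\le CL/n$, and

$$
|K\cap H|\le v:=\max\Big\{\frac{CL^{d+1}}{na},\ \frac{2^d}n\Big\}.
$$

If $v>2^{-3d-2}$, then $a\lesssim1/n$, which agrees with both bounds in (5.9).

Otherwise Lemma 2 provides a point $y$, which belongs to $A_*$. Lemma 1(i) then gives an index $i$ with

$$
x\in y_i+5D_i\subset O_i,\qquad 1/n\le|D_i|\le Cv.
$$

Hence $x$ belongs to some $U_k$. Since smaller boxes were listed first, $2^{-k}\le Cv$. If the first term realizes the maximum defining $v$, this gives $a\lesssim2^k/n$. If the second does, then $2^k/n\ge c$, and we use $a\lesssim1$. This proves (5.9).

5.5.3. *The contribution of $U_k$.* Put $N=2^{k(d-1)/(d+1)}$, so that $N\le n^{(d-1)/(d+1)}$. There are at most $CN$ boxes in layer $k$, of total volume at most $CN2^{-k}$. Let $b\lesssim2^k/n$ be the bound in (5.9).

If $d\le3$, we simply use

$$
\int_{U_k}|h|\lesssim N/n\le n^{-2/(d+1)}\le\varepsilon.
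$$

Let $d\ge4$. The functions $\min(f/b,1)$ and $\min(g/b,1)$ are log-concave, and they equal $f/b$ and $g/b$ on $U_k$. Apply Lemma 5 to them on each $P_i\subset O_i$, and sum over $i\in I_k$. Condition (b) gives

$$
\begin{aligned}
\int_{U_k}|h|
&\lesssim bN2^{-k}2^{-J}+\sqrt{N2^{-k}}\sum_{j=0}^J2^{J/2-j}\Big(\frac{b\sqrt{N2^{jd}}}n\Big)^{1/2}\\
&\lesssim\frac Nn\big(2^{-J}+N^{-1/4}2^{J(d-2)/4}\big)
\end{aligned}
$$

for $J\le\log_2n$. Choose $2^J\le N^{1/(d+2)}<2^{J+1}$. Then

$$
\int_{U_k}|h|\lesssim N^{(d+1)/(d+2)}/n\le n^{-3/(d+2)}.
$$

Finally, by (5.9), (5.4) and $\|f\|_\infty\ge c$, the complement of $A\cup\bigcup_kU_k$ has $f$-mass $\lesssim n^{-1/2}\le\varepsilon$. Adding the contributions to $\|h\|_1=2\int h_+$ gives $\|h\|_1\lesssim\varepsilon+n^{-3/(d+2)}$. $\square$

5.6. *Proof of Theorem* 4(i). The first inequality holds because a sample from a known $f$ can be simulated.

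Let $\psi\ne0$ be smooth and compactly supported in $]0,1[^d$, with $\int\psi=0$. Put $u=1/\lceil n^{2/(d+8)}\rceil$. For signs $\sigma_l$ indexed by $l\in\{0,\dots,u^{-1}-1\}^d$, define

$$
g_\sigma(x)=f(x)+\kappa u^2\sum_l\sigma_l\psi(x/u-l).
$$

The perturbation is supported in $[0,1]^d$ and has $C^2$-norm at most $C\kappa$. Since the Hessian of $-\log f$ is the identity, $g_\sigma\in\mathcal F_d$ for small $\kappa$. Also $\|g_\sigma-f\|_1=\kappa u^2\|\psi\|_1$.

Put $a_l=\kappa^2u^4\int\psi(x/u-l)^2/f(x)\,dx\le C\kappa^2u^{d+4}$. Under $f$, the likelihood ratio of the uniform mixture over $\sigma$ has second moment

$$
\mathbb E_{\sigma,\sigma'}\Big(1+\sum_l\sigma_l\sigma_l'a_l\Big)^n\le\prod_l\cosh(na_l)\le\exp(C\kappa^4n^2u^{d+8})\le e^{C\kappa^4}.
$$

For small $\kappa$, the total variation distance between the mixture and the null law is less than $1-\alpha-\beta$. $\square$

5.7. *Proof of Theorem* 4(ii).

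5.7.1. *A random cut.* Write points as $(x,z)\in\mathbb R^{d-1}\times\mathbb R$, and put $y=z-|x|^2$. The change of variables $(x,z)\mapsto(x,y)$ preserves volume. Let

$$
W=\{|x|^2\le y\le9\},\qquad G(s)=\min\{1,(2-s)_+/4\}.
$$

The function $G$ is nonincreasing and log-concave. Choose nonzero smooth functions $\eta$ and $\omega$, compactly supported in $]-1,1[$ and $\{|x|<1\}$ respectively. Set $\psi=\eta^{(d+1)}$.

For $0<t\le1/2$ and $\theta=(a,b)\in\Theta=[3,4]\times\{b\in\mathbb R^{d-1}:|b|\le1\}$, define

$$
s_\theta=\frac{a+\langle b,x\rangle-y}t,\qquad G_\theta=G(s_\theta),\qquad\Psi_\theta=\kappa\,\psi(s_\theta)\,\omega(x).
$$

Then $\Psi_\theta$ is supported in $W$, $\int\Psi_\theta=0$ and $\|\Psi_\theta\|_1=\kappa t\|\psi\|_1\|\omega\|_1$. Moreover, $G_\theta=1$ on $\{z\ge2|x|^2\}\setminus W$. Indeed, at a point with $z\ge2|x|^2$ and $G_\theta<1$, we have $|x|^2\le y<5+|x|$, which forces $y<8$.

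Since $s_\theta$ is convex in $(x,z)$, the function $G_\theta$ is log-concave. We check that $G_\theta\pm\Psi_\theta$ is log-concave too, for a small $\kappa$ independent of $t$ and $\theta$.

On $|s|\le1$, the function $\Phi(s)=-\log G(s)$ satisfies $\Phi'\ge1/3$ and $\Phi''\ge1/9$. There, $-\log(G(s)\pm\kappa\psi(s)\omega(x))$ differs from $\Phi(s)$ by at most $C\kappa$ in $C^2$-norm in the variables $(s,x)$. Along a line in the variables $(x,z)$, we have $\ddot s_\theta=2|\dot x|^2/t\ge4|\dot x|^2$. So on $\{|s_\theta|<1\}$, the second derivative of $-\log(G_\theta\pm\Psi_\theta)$ is at least

$$
4(\tfrac13-C\kappa)|\dot x|^2+\tfrac19\dot s_\theta^{\,2}-C\kappa(|\dot x|^2+\dot s_\theta^{\,2})\ge0.
$$

Off the support of $\Psi_\theta$, the function equals $-\log G_\theta$. It is thus locally convex, hence convex, on its convex domain $\{s_\theta<2\}$. We fix such a $\kappa$, small enough that also $0\le G_\theta\pm\Psi_\theta\le1$.

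5.7.2. *The two priors.* Let $K=\{2|x|^2\le z\le2R^2\}$, with $R$ chosen so that $|K|=4n$. Then $R$ is of order $n^{1/(d+1)}$. The affine maps

$$
\tau_w(x,z)=(x-w,\ z-4\langle w,x\rangle+2|w|^2)
$$

preserve volume and the quantity $z-2|x|^2$. Let $w$ range over the $N$ points of $7\mathbb Z^{d-1}$ with $|w|\le R/2$. Then $N$ is of order $n^{(d-1)/(d+1)}$, and the sets $W_w=\tau_w^{-1}(W)$ are disjoint subsets of $K$.

Independently for each $w$, declare $w$ active with probability $1/2$, draw $\theta_w$ uniformly in $\Theta$, and draw a uniform sign $\sigma_w$. Set

$$
\tilde f=\mathbb I_K\prod_{w\text{ active}}G_{\theta_w}\circ\tau_w,\qquad
\tilde g=\mathbb I_K\prod_{w\text{ active}}(G_{\theta_w}+\sigma_w\Psi_{\theta_w})\circ\tau_w.
$$

These functions are log-concave. Within $K$, the factor indexed by $w$ differs from $1$ only on $W_w$. They have the same integral, which lies in $[2n,4n]$. With probability tending to $1$, at least $N/4$ indices are active, and then their normalizations $f,g\in\mathcal F_d$ satisfy

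$$
\|f-g\|_1\ge ctN/n.\tag{5.10}
$$

Let $\mathbb P_0$ be the law of two Poisson processes which, given these choices, are independent with intensities $(\tilde f,\tilde f)$. Define $\mathbb P_1$ in the same way with $(\tilde f,\tilde g)$. Both laws are products over the sets $W_w$ and the rest of $K$, and they agree on that last part.

5.7.3. *The divergence on one set $W_w$.* Work on $W$, with scalar products in $\mathbb L_2(W)$. Let $\mathcal L_F$ be the likelihood ratio of a Poisson process of intensity $F$ with respect to one of intensity $1$. Under intensity $1$,

$$
\mathbb E[\mathcal L_F\mathcal L_{F'}]=\exp\langle F-1,F'-1\rangle.
$$

With respect to two independent processes of intensity $1$, the two mixtures have densities

$$
p_0=\tfrac12+\tfrac12\mathbb E_\theta[\mathcal L_{G_\theta}\otimes\mathcal L_{G_\theta}],\qquad
p_1=\tfrac12+\tfrac12\mathbb E_{\theta,\sigma}[\mathcal L_{G_\theta}\otimes\mathcal L_{G_\theta+\sigma\Psi_\theta}].
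$$

The inactive case ensures that $p_0\ge1/2$. For independent $\theta,\theta'$, put

$$
\xi=\langle\Psi_\theta,G_{\theta'}-1\rangle,\qquad
\xi'=\langle\Psi_{\theta'},G_\theta-1\rangle,\qquad
\zeta=\langle\Psi_\theta,\Psi_{\theta'}\rangle.
$$

Expanding $(p_1-p_0)^2$ gives

$$
\chi^2(p_1,p_0)\le\tfrac12\mathbb E\Big[e^{2\langle G_\theta-1,G_{\theta'}-1\rangle}\big(e^{\sigma\xi+\sigma'\xi'+\sigma\sigma'\zeta}-e^{\sigma\xi}-e^{\sigma'\xi'}+1\big)\Big].
$$

The average of the last factor over the independent signs $\sigma,\sigma'$ is

$$
(\cosh\xi-1)(\cosh\xi'-1)+\cosh\xi\cosh\xi'(\cosh\zeta-1)+\sinh\xi\sinh\xi'\sinh\zeta.
$$

All the scalar products are bounded by a constant. Hence

$$
\chi^2(p_1,p_0)\le C\,\mathbb E[\xi^2\xi'^2+\zeta^2].\tag{5.11}
$$

Put $\ell(x)=a'-a+\langle b'-b,x\rangle$, so that $s_{\theta'}=s_\theta+\ell(x)/t$. Consider the functions

$$
v\mapsto\int\psi(s)\psi(s+v)\,ds,\qquad
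v\mapsto\int\psi(s)(G(s+v)-1)\,ds=-\int\eta^{(d)}(s)G'(s+v)\,ds.
$$

Each is the $d$th derivative of a smooth function supported in $[-3,3]$. Integrating first in $y$, we see that $\zeta$ and $\xi$ both have the form

$$
t\int\omega_0(x)\,\gamma^{(d)}(\ell(x)/t)\,dx,
$$

where $\gamma$ and $\omega_0$ are fixed smooth functions supported in $[-3,3]$ and $\{|x|<1\}$.

This quantity vanishes unless $|a-a'|\le|b-b'|+3t$. It is at most $Ct$ in absolute value. After $d$ integrations by parts in the direction of $b'-b$, it is also at most $Ct(t/|b-b'|)^d$. By symmetry the same bounds hold for $\xi'$, so

$$
|\xi|+|\xi'|+|\zeta|\le Ct\,(1+|\theta-\theta'|/t)^{-d}.
$$

Since $\theta$ has a bounded density on $\mathbb R^d$, (5.11) yields

$$
\chi^2(p_1,p_0)\le Ct^{d+2}.
$$

5.7.4. *Conclusion.* By the product structure, $\chi^2(\mathbb P_1,\mathbb P_0)\le\exp(CNt^{d+2})-1$. Take $t=cN^{-1/(d+2)}$, with $c$ so small that the total variation distance is at most $(1-\alpha-\beta)/2$.

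With probability tending to $1$, both processes have at least $n$ points. Choosing $n$ points at random from each then gives independent i.i.d. samples from the normalized intensities. A level $\alpha$ two-sample test with power $1-\beta$ at the separation (5.10) would therefore distinguish $\mathbb P_0$ from $\mathbb P_1$ with total error at most $\alpha+\beta+o(1)$. This is impossible for large $n$. Hence

$$
\rho_n^{\rm two}\ge cN^{(d+1)/(d+2)}/n\ge cn^{-3/(d+2)}.\qquad\square
$$

## REFERENCES

[1] ABDELKADER, A. and MOUNT, D. M. (2018). Economical Delone sets for approximating convex bodies. In *Proc. SWAT 2018*.

[2] ARIAS-CASTRO, E., PELLETIER, B. and SALIGRAMA, V. (2018). Remember the curse of dimensionality: The case of goodness-of-fit testing in arbitrary dimension. *J. Nonparametr. Stat.* **30** 448–471.

[3] BÁRÁNY, I. (2008). Random points and lattice points in convex bodies. *Bull. Amer. Math. Soc.* **45** 339–365.

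[4] BÁRÁNY, I. and LARMAN, D. G. (1988). Convex bodies, economic cap coverings, random polytopes. *Mathematika* **35** 274–291.

[5] CHAN, S.-O., DIAKONIKOLAS, I., VALIANT, G. and VALIANT, P. (2014). Optimal algorithms for testing closeness of discrete distributions. In *Proc. SODA 2014*.

[6] DIAKONIKOLAS, I., KANE, D. M. and LIU, S. (2024). Testing closeness of multivariate distributions via Ramsey theory. In *Proc. STOC 2024*.

[7] DIAKONIKOLAS, I., KANE, D. M. and NIKISHKIN, V. (2015). Testing identity of structured distributions. In *Proc. SODA 2015*.

[8] DIAKONIKOLAS, I., KANE, D. M. and NIKISHKIN, V. (2015). Optimal algorithms and lower bounds for testing closeness of structured distributions. In *Proc. FOCS 2015*.

[9] DIAKONIKOLAS, I., KANE, D. M. and PEEBLES, J. (2019). Testing identity of multidimensional histograms. In *Proc. COLT 2019*.

[10] DIAKONIKOLAS, I., KANE, D. M. and STEWART, A. (2017). Learning multivariate log-concave distributions. In *Proc. COLT 2017*.

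[11] FROMONT, M. and LAURENT, B. (2006). Adaptive goodness-of-fit tests in a density model. *Ann. Statist.* **34** 680–720.

[12] FROMONT, M., LAURENT, B. and REYNAUD-BOURET, P. (2013). The two-sample problem for Poisson processes: Adaptive tests with a nonasymptotic wild bootstrap approach. *Ann. Statist.* **41** 1431–1461.

[13] HAUSSLER, D. and WELZL, E. (1987). $\varepsilon$-nets and simplex range queries. *Discrete Comput. Geom.* **2** 127–151.

[14] INGSTER, YU. I. (1993). Asymptotically minimax hypothesis testing for nonparametric alternatives. I–III. *Math. Methods Statist.* **2**.

[15] KIM, A. K. H. and SAMWORTH, R. J. (2016). Global rates of convergence in log-concave density estimation. *Ann. Statist.* **44** 2756–2779.

[16] KUR, G., DAGAN, Y. and RAKHLIN, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

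[17] LEPSKI, O. V. and SPOKOINY, V. G. (1999). Minimax nonparametric hypothesis testing: The case of an inhomogeneous alternative. *Bernoulli* **5** 333–358.

[18] MACBEATH, A. M. (1952). A theorem on non-homogeneous lattices. *Ann. of Math.* **56** 269–293.

[19] SAMWORTH, R. J. (2018). Recent progress in log-concave density estimation. *Statist. Sci.* **33** 493–509.
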